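\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\begriff}[1]{\textbf{#1}}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\Hd}{\mathcal H}
\newcommand{\Or}{\mathcal O}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\begin{document}

\title{How long it takes to make a triangulation of $S^3$ polytopal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\T$ be a triangulation of $S^3$ with $n$ tetrahedra. King bounded
its polytopality $p(\T)$, and the number $d(\T)$ of edge expansions
needed to make it polytopal, by exponential functions of $n^2$. We prove
$p(\T)<2^{8n}$ and $d(\T)<2^{18n}$. By King's examples, both bounds are
optimal up to the constant in the exponent.

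If contractions are allowed too, polynomially many steps suffice. We
show that $O(n^3)$ Pachner moves transform $\T$ into the boundary of the
$4$--simplex, through triangulations with $O(n^2)$ tetrahedra. The
previous bounds, due to King and to Mijatovi\'c, were exponential in
$n^2$.
\end{abstract}

\subjclass[2020]{Primary 57Q15, 52B11; Secondary 57K30, 52B22}
\keywords{Polytopality, Pachner move, normal surface, bridge number,
recompression}

\maketitle

\section{Introduction}

\subsection{Method and results}

Triangulations in this paper are simplicial complexes. A triangulation
of $S^3$ is \begriff{polytopal} if it can be realized as the boundary of
a convex $4$--polytope. Every triangulation $\T$ of $S^3$ becomes
polytopal after sufficiently many \begriff{expansions}, the inverses of
edge contractions. King~\cite{king} denoted the least number of
expansions by $d(\T)$ and studied it by means of sweep-outs.

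Let $\Gamma$ be the $1$--skeleton of $\T$ or of its dual. Consider an
embedding $H\colon S^2\times I\to S^3$ in general position whose image
contains the corresponding $2$--skeleton. Its critical points on
$\Gamma$ are the vertices of $\Gamma$ and the tangencies of $\Gamma$
with level spheres. Their number is $c(H,\Gamma)$. The
\begriff{polytopality} $p(\T)$ is the minimum of $c(H,\Gamma)$ for the
dual graph $\Gamma$. If $\T$ has $n$ tetrahedra, then by
\cite[Theorem~1.6 and Lemma~2.2]{king},
\begin{align}
 d(\T)&\le 512\,p(\T)^2+869\,p(\T)+376,\label{eq:dp}\\
 p(\T)&<(2n+1)\,c(H,\T^1)+5n\quad\text{for every such $H$}.\label{eq:pc}
\end{align}
Using~\cite{kingsize}, King deduced $p(\T)<2^{200n^2}$ and
$d(\T)<2^{401n^2}$. In the other direction, he found triangulations with
at most $856m+534$ tetrahedra and $p(\T)>2^{m-1}$, and he proved
$d(\T)>p(\T)/(2n+1)-n-\frac53$. Our first result closes the gap between
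$n$ and $n^2$ in the exponent.

\begin{theorem}\label{thm:main}
Every triangulation $\T$ of $S^3$ with $n$ tetrahedra satisfies
$$p(\T)<2^{8n}\qquad\text{and}\qquad d(\T)<2^{18n}.$$
Hence the maxima of $p$ and of $d$ over the triangulations with at most
$n$ tetrahedra are both $2^{\Theta(n)}$.
\end{theorem}

It follows from the next statement, which improves the bound
$2^{196n^2}$ of~\cite{kingsize}.

\begin{theorem}\label{thm:sweep}
There is an embedding $H$ as above with $c(H,\T^1)\le 8n\,2^{6n}$. In
particular, any link in $\T^1$ has bridge number at most $4n\,2^{6n}$.
\end{theorem}

Now allow moves in both directions. King~\cite{king} related any two
triangulations of $S^3$ with at most $n$ tetrahedra by fewer than
$2^{201n^2}$ contractions and expansions. Mijatovi\'c~\cite{mijatovic}
obtained a bound $2^{O(n^2)}$ for \begriff{Pachner moves}, that is, for
the bistellar moves $1$--$4$, $2$--$3$ and their inverses. Whether a
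polynomial bound holds has remained open; see the introduction
of~\cite{lackenbyAC}. We show that it does.

\begin{theorem}\label{thm:pachner}
Every triangulation of $S^3$ with $n$ tetrahedra can be transformed into
the boundary of the $4$--simplex by $O(n^3)$ Pachner moves. All
intermediate triangulations are simplicial and have $O(n^2)$ tetrahedra.
\end{theorem}

A Pachner move is a composition of at most two contractions and
expansions. Thus $O(n^3)$ contractions and expansions make $\T$
polytopal, whereas expansions alone may require exponentially many
steps. Theorem~\ref{thm:pachner} also applies to non-simplicial
triangulations, after $O(n)$ preliminary moves; see
Subsection~\ref{sec:star}. We do not know whether the exponent $3$ is
optimal, and we do not claim that the moves can be found in polynomial
time.

\subsection{Outline and organization of the proofs}

As in~\cite{kingsize,mijatovic}, we start from the system of spheres
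used in the Rubinstein--Thompson algorithm~\cite{rubinstein,thompson},
and we build it one sphere at a time. In those papers each of the $O(n)$
steps may multiply the weight by $2^{O(n)}$. We show that a suitable
step multiplies it by at most $2^{6r}$, where $r$ counts the tetrahedra
that receive their first quadrilateral or octagon. These numbers add up
to at most $n$. The argument combines Tollefson's quadrilateral
coordinates~\cite{tollefson}, an exchange argument of Jaco and
Tollefson~\cite{jacotollefson}, and the observation behind
crushing~\cite{jacorubinstein} that a tetrahedron is used up only once.
The resulting system $S$ yields a constructible decomposition of $S^3$
into $O(n)$ balls, and this gives Theorems~\ref{thm:main}
and~\ref{thm:sweep}. All this is done in Section~\ref{sec:poly}.

Section~\ref{sec:moves} relates that decomposition to $\T$ by few moves,
although $S$ may have exponential weight. We regard the regions between
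parallel discs of $S$ as the letters of words, and we repeatedly merge
neighboring letters in pairs. This is a geometric form of Je\.z's
recompression of word equations~\cite{jez}. (Word equations were applied
to normal curves and surfaces in~\cite{sss}.) There are $O(n)$ rounds.
Each is described by a cellular decomposition of size $O(n^2)$ and costs
$O(n^2)$ moves. The obstacle to merging is a letter that is its own
neighbor, which happens when $S$ spirals. In
Subsection~\ref{sec:spirals} we use the fixed point theory of plane
homeomorphisms to show that a spiral has only $O(n)$ turns.

\section{Polytopality}\label{sec:poly}

\subsection{A small system of spheres}\label{sec:system}

We work in the PL category, and all implied constants are absolute. Let
$\T$ be a triangulation of $S^3$ with $n$ tetrahedra. Then $n\ge5$, and
$\T$ has at most $n$ vertices and at most $2n$ edges. A prime on a
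cellular decomposition denotes barycentric subdivision. Let $\Hd$ be the
decomposition dual to $\T'$. It has one $3$--cell $h_\sigma$, the
\begriff{handle} of $\sigma$, for each simplex $\sigma$ of $\T$. Two
handles meet only if their simplices are incident, and then they meet in
a $2$--cell.

By a \begriff{surface} we mean a closed embedded surface that meets the
tetrahedra in normal triangles, quadrilaterals and octagons. It is
\begriff{normal} if there are no octagons. Its weight $\|G\|$ is the
number of points of $G\cap\T^1$. We position a surface so that it meets
$h_\sigma$ in one disc for each component of its intersection with
$\sigma$. These discs are the edge, face and tetrahedron
\begriff{tiles}. We take $\partial h_v$ as the link of a vertex $v$. At
every vertex of the tiling one tile of each kind is present, so any set
of tiles forms a subsurface. Two tiles are \begriff{adjacent} if they
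share an edge. Tiles or surfaces are \begriff{parallel} if they are
normally isotopic. Disjoint parallel surfaces cobound a product.

A \begriff{system} is a surface $S$ that consists of spheres and
contains $S_0=\bigcup_v\partial h_v$. The closures of the components of
$S^3\setminus S$ are its \begriff{pieces}. The system cuts the handles
of edges, faces and tetrahedra into balls. A ball between two parallel
tiles is a \begriff{slab}. It is a product of a tile with $I$, and its
vertical sides are its \begriff{walls}. We shall often use the following
fact.
\begin{equation}\label{eq:wall}
\parbox{.8\textwidth}{If two adjacent tiles bound slabs on the same
side, then these slabs have a wall in common.}
\end{equation}
The other balls are \begriff{guts cells}. There is one in each face
handle, called a \begriff{beam}, and there are one or two in each
tetrahedron handle, called \begriff{hubs}. A tetrahedron is
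\begriff{free} if $S$ has only triangles in it. It then has a single
hub, a truncated tetrahedron, which we call \begriff{central}. If $S$
has quadrilaterals in a tetrahedron, its two hubs are truncated prisms.

A \begriff{parallelity component} is a component of the union of the
slabs. It is an $I$--bundle, and it is a product. Indeed, the zero
section of a twisted bundle could be capped off by discs in $S$, giving
a closed non-orientable surface in $S^3$. We call the two ends of the
product its \begriff{faces}. A system is \begriff{tight} if all these
faces are discs. For example, $S_0$ is tight.

Let $S$ be tight, and let $X$ be a piece with normal boundary that is
not a vertex handle. For a surface $G\subset X$, let $q(G)$ list the
numbers of quadrilaterals and octagons of each type in the central hubs
of $X$. A non-negative integer vector $q$ of this format is
\begriff{compatible} if it has at most one non-zero entry per hub. Write
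$|q|$ for the sum of its entries.

\begin{lemma}\label{lem:coord}
There is an integer matrix $A$, whose columns have $\ell^1$--norm at
most $16$, with the following properties.
\begin{enumerate}
\item A compatible vector $q$ comes from a surface in $X$ if and only if
$Aq=0$.
\item In that case it comes from exactly one surface $G_q$ without
boundary-parallel components, up to normal isotopy. The other surfaces
with vector $q$ arise from $G_q$ by adding boundary-parallel spheres.
\item $\|G_q\|\le18\,|q|\,\|S\|$.
\item $\chi(G_{q_1})+\chi(G_{q_2})\ge\chi(G_{q_1+q_2})$ if $q_1+q_2$ is
compatible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda$ be the graph whose vertices are the tiles of $\partial X$
on hubs of $X$, and whose edges are the tiles of $\partial X$ on beams
of $X$. The rest of $\partial X$ consists of the faces of parallelity
components, which are disjoint discs. So $\Lambda$ has one component on
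each boundary sphere, and the boundaries of these discs generate its
cycles.

For a vertex $y$ of $\Lambda$, let $t(y)$ count the tiles of $G$
parallel to $y$ in the hub at $y$. An edge of $\Lambda$ from $y$ to $z$
gives the matching equation
$$t(y)+\ell_y=t(z)+\ell_z .$$
Here $\ell_y$ and $\ell_z$ count the discs recorded in $q$, in the hubs
at $y$ and $z$, that have an arc parallel to this edge. Conversely, a
non-negative solution $(t,q)$ with $q$ compatible defines a surface in
the guts cells. It meets the vertical boundary of each parallelity
component $D\times I$ in parallel circles, and it closes up uniquely by
copies of $D$. The Euler characteristic is linear in $(t,q)$.

The equations can be solved for $t$ if and only if the differences
$\ell_y-\ell_z$ sum to zero around each of the discs. This is the system
$Aq=0$. A disc recorded in $q$ has at most $8$ arcs, and each arc
contributes to two equations, which gives the bound on the columns.

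The solution $t$ is unique up to a constant on each component of
$\Lambda$. Raising this constant by one adds a boundary-parallel sphere.
So $G_q$ is the solution with $\min t=0$ on each component. This proves
(1), (2) and (4). Following simple paths in $\Lambda$ gives $t\le8|q|$
for $G_q$. Every parallelity component has a wall on a beam, and $G_q$
crosses that wall at most $2(8|q|+|q|)$ times. There are fewer than
$\|S\|$ slabs in edge handles, so (3) follows.
\end{proof}

Order the vectors $q$ by their total number of octagons, and break ties
lexicographically. This is a well-order, it is preserved by addition,
and $0$ is its minimum. A \begriff{least sphere} in $X$ is a sphere $F$
for which $q(F)$ is non-zero and as small as possible.

\begin{lemma}\label{lem:step}
Let $F$ be a least sphere in $X$, and let $q(F)$ have $r$ non-zero
entries. Then $\|S\cup F\|\le2^{6r}\|S\|$, and $S\cup F$ is tight.
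\end{lemma}

\begin{proof}
Put $q=q(F)$, so that $F=G_q$. Suppose that $q$ is a sum of two non-zero
non-negative integer solutions $q_1,q_2$ of $Ax=0$. By
Lemma~\ref{lem:coord}(4), some $G_{q_j}$ has a component of positive
Euler characteristic. It is a sphere with a non-zero vector smaller than
$q$, a contradiction.

We now estimate $q$ as in~\cite{hlp}. Consider the cone of non-negative
solutions supported within the support of $q$. By Cramer's rule, its
extreme rays have integer generators with entries at most $16^{r-1}$.
The vector $q$ is a positive combination of at most $r$ of them, and by
the preceding paragraph no coefficient exceeds $1$. Hence
$|q|\le r^216^{r-1}$, and
$$\|S\cup F\|\le(1+18r^216^{r-1})\|S\|\le2^{6r}\|S\|.$$

A parallelity component of $S\cup F$ that misses $F$ is one of $S$. So
let $P\times I$ have faces $P_0\subset F$ and $P_1\subset G$, where
$G=F$ or $G$ is a component of $\partial X$. The surface $P$ is not
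closed, since $F$ is not boundary-parallel. Suppose that it has at least
two boundary circles. For such a circle $\sigma$, let $D\subset F$ and
$D^*\subset G$ be the complementary discs of $P_0$ and $P_1$ that are
bounded by $\sigma\times0$ and $\sigma\times1$.

If $G=F$, choose $\sigma$ so that $P_1\not\subset D$. The circles
$\sigma\times\{0,1\}$ cut $F$ into two discs and an annulus. In the ball
bounded by $F$ that contains $\sigma\times I$, the two discs lie on one
side of $\sigma\times I$ and the annulus lies on the other. So the
annulus contains both $P_0$ and $P_1$, and the two discs are $D$ and
$D^*$.

In either case, push $F$ off itself towards $P\times I$ and replace the
copy of $D$ by a copy of $D^*$. (If $G=F$, the new copy of $D^*$ lies
farther from $F$ than the old one.) This gives an embedded sphere
$F^*\subset X$ disjoint from $S\cup F$. Define $G^*$ from $G$ in the
same way, replacing $D^*$ by $D$. Then
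$$q(F^*)+q(G^*)=q(F)+q(G)\le2q(F),$$
where $q(G)=0$ if $G\ne F$.

The sphere $F^*$ runs through $P\times I$. So if it is parallel to a
component of $S\cup F$, it is parallel to $F$ or to $G$. But a tile of
$D$ next to $P_0$ bounds a guts cell on the side of $P\times I$, and
$F^*$ contains no copy of that tile. Hence $F^*$ is not parallel to $F$.
If $G\neq F$, a tile of $G$ just beyond another boundary circle of $P_1$
shows likewise that $F^*$ is not parallel to $G$. By
Lemma~\ref{lem:coord}(2), $q(F^*)$ is neither $0$ nor $q(F)$. Therefore
$q(F^*)>q(F)$. The same holds for $G^*$, which contradicts the displayed
inequality.
\end{proof}

We need the following theorem of Rubinstein and
Thompson~\cite{rubinstein,thompson}. \emph{Take a maximal family of
disjoint, pairwise non-parallel normal spheres in a triangulated $S^3$.
Then each complementary piece with connected boundary, other than a
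vertex neighborhood, contains a sphere with exactly one octagon.}

\begin{construction}\label{con:S}
Start with $S_0$. As long as some piece contains a normal sphere with
$q\ne0$, add a least sphere of that piece. This sphere is normal. When
the process stops, the system is a maximal family, by
Lemmas~\ref{lem:coord} and~\ref{lem:step}. Then add a least sphere in
each piece with connected boundary that is not a vertex handle. By the
theorem just quoted, it exists and has exactly one octagon.

Let $F_i$ be the $i$--th sphere added, and put $S_i=S_{i-1}\cup F_i$.
From now on $S$ denotes the final system. Every $S_i$ is tight. A step
with $r$ as in Lemma~\ref{lem:step} lowers the number of free tetrahedra
by $r\geq 1$. So the process terminates, and since $\|S_0\|\le4n$,
\begin{equation}\label{eq:weight}
\|S\|\le4n\,2^{6n}.
\end{equation}
\end{construction}

\subsection{A constructible decomposition}\label{sec:rooms}

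Consider a hub of $S$ that is bounded by an octagon. It is also bounded
by two triangles, and it meets two beams. The walls on its boundary form
three strips. One strip is a single wall with both horizontal edges on
the octagon, and it runs from one beam to the other. Each of the other
two runs around a triangle, from a beam back to the same beam. Cut the
hub along two parallel discs, each bounded by an arc across the single
wall and an arc in the octagon. We count the middle part as a beam and
the two outer parts as hubs.

The \begriff{rooms} are the hubs, the beams, the parallelity components
of $S$ and the vertex handles. They are balls, and there are $O(n)$ of
them. A ball is \begriff{constructible} if it is a room, or if it is the
union of two constructible balls that meet in a disc. The next proof
follows Matveev's treatment of sphere recognition by collapsing
spines~\cite[Chapter~5]{matveev}.

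\begin{proposition}\label{prop:constr}
For any vertex $v_0$, the closure of $S^3\setminus h_{v_0}$ is
constructible.
\end{proposition}

\begin{proof}
Let $X$ be a piece that is not a vertex handle. Its hubs, beams and
parallelity components are the $0$--, $1$-- and $2$--handles of a handle
decomposition. Form a graph whose vertices are the components of
$\partial X$, and whose edges are the $2$--handles, each joining the
spheres that contain its faces. This graph is connected, because $X$ is
connected and the tiles on any guts cell are linked by the walls on that
cell. Choose a spanning tree and call its $2$--handles \emph{drilled}.
Removing them from $X$ leaves a ball $X_0$, since the complement of
$X_0$ is a tree of balls.

We claim that $X_0$ is constructible. If the remaining $2$--handles run
over some beam exactly once, remove that beam together with the
$2$--handle. These two rooms meet in a disc, and their union meets the
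rest in a disc. So the rest is again a ball, and it suffices to
construct it. Repeat this as long as possible. If no $2$--handle
survives, we are left with a tree of hubs and beams, which is
constructible.

Suppose that some $2$--handles survive. Let $Q$ be their union with the
beams and hubs that they meet. We obtain $Q$ from a ball by deleting
$1$--handles and isolated $0$--handles, so $\partial Q$ consists of
spheres. Each beam of $Q$ is traversed two or three times. In
particular, $Q$ contains no beam cut out of an octagonal hub.

On a hub of $Q$, the beams and $2$--handles of $Q$ trace out a graph
with all degrees at least two. It is a subgraph of $K_4$ for a central
hub, a subgraph of the theta graph for a prism, and a single loop for a
part of an octagonal hub. Such a graph is connected, and each of its
complementary discs can be pushed into the hub to become a normal
triangle or quadrilateral. Thus a component of $\partial Q$ yields a
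normal sphere in $X$ that misses the drilled handles.

By maximality, this sphere is parallel to a normal component $G$ of
$\partial X$. It therefore meets every $2$--handle of $X$ with a face on
$G$. If $\partial X$ is disconnected, one of these is drilled. If
$\partial X$ is connected, it has an octagon, by
Construction~\ref{con:S}. Both cases are contradictory, and the claim
follows.

For a sphere $F$ of $S$, let $B_F$ be the ball bounded by $F$ that does
not contain $h_{v_0}$. We show by induction on the number of its pieces
that $B_F$ is constructible. This is clear for a vertex handle.
Otherwise let $X\subset B_F$ be the piece along $F$, and root the above
spanning tree at $F$. Go through the other components $G$ of
$\partial X$ from the leaves towards the root. For each of them, attach
to the ball built so far first $B_G$, and then the drilled handle that
leads from $G$ towards the root. Starting from $X_0$, every attachment
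is along a disc, and we end with $B_F$. Finally take
$F=\partial h_{v_0}$.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:sweep}.}
Let the ball $B$ be a union of rooms. Let $c(B)$ be the least number of
critical points on $\T^1$ of a sweep-out of $B$ by concentric spheres,
starting at a small sphere disjoint from $\T^2$. A hub or beam has
$c=0$, and a vertex handle has $c=1$. A parallelity component meets
$\T^1$ in vertical arcs, and one critical point per arc suffices.

If $B_1$ and $B_2$ meet in a disc $D$, then
$$c(B_1\cup B_2)\le c(B_1)+c(B_2)+\#(D\cap\T^1);$$
compare~\cite{ehrenborg}. To see this, sweep out $B_1$. Push a thin
finger through $D$ to the center of $B_2$, transversely to its spheres
and avoiding $\T^1$. Inflate the tip along the sweep-out of $B_2$ until
only a collar of $\partial B_2$ is left. Closing the gap along $D$ then
costs one critical point for each point of $D\cap\T^1$.

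Apply this to Proposition~\ref{prop:constr}, and finish by sweeping out
$h_{v_0}$ in reverse. Let $\T$ have $V$ vertices and $E=V+n$ edges. The
parallelity components contain $\|S\|-E$ arcs of $\T^1$, and each point
of $S\cap\T^1$ lies in at most one gluing disc. Hence
$$c(H,\T^1)\le V+(\|S\|-E)+\|S\|\le 8n\,2^{6n}$$
by~\eqref{eq:weight}. A link in $\T^1$ has at most half as many maxima.
\qed

\medskip\noindent\emph{Proof of Theorem~\ref{thm:main}.}
Since $n\ge5$, Theorem~\ref{thm:sweep} and~\eqref{eq:pc} give
$p(\T)<(2n+1)\,8n\,2^{6n}+5n<2^{8n}$. Then~\eqref{eq:dp} gives
$d(\T)<2^{16n+10}\le2^{18n}$. The lower bounds are King's. \qed

\section{Pachner moves}\label{sec:moves}

\subsection{Starring}\label{sec:star}

All cellular decompositions below are regular. The \begriff{size} of a
decomposition $Y$ is the number of tetrahedra of $Y'$. A union of
$3$--cells is \begriff{shellable} if the cells can be ordered so that
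each meets the union of its predecessors in a disc. To \begriff{star} a
triangulated ball is to replace it by the cone over its boundary. The
following facts are standard; compare~\cite{lickorish,kalelkar}.

\begin{lemma}\label{lem:star}
In a triangulation $\T^*$ of $S^3$ with $N$ tetrahedra, the following
hold.
\begin{enumerate}
\item A shellable ball with $k$ tetrahedra can be starred by $k$ Pachner
moves.
\item A shellable union of $3$--cells, each triangulated as a cone over
its boundary, is shellable as a union of tetrahedra.
\item If $\T^*$ subdivides a decomposition $Y$ and is shellable on each
$3$--cell of $Y$, then $O(N)$ moves relate $\T^*$ to $Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Insert a new vertex in the first tetrahedron, and extend its star
over the other tetrahedra in the shelling order. Each extension is one
move. All new simplices contain the new vertex, so the triangulation
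stays simplicial.

(2) The boundary sphere of each cell has a shelling that begins with the
disc along which the cell is attached. Take the cones over its triangles
in that order.

(3) Star each $3$--cell. Next, for each $2$--cell, star its join with
the two adjacent cone points. Finally, for each $1$--cell, star its join
with the cycle of cone points around it. All these balls are shellable,
they have $O(N)$ tetrahedra in total, and the result is $Y'$.
\end{proof}

We say that $Z$ is a \begriff{slicing} of $Y$ if $Z$ subdivides $Y$ and
each $3$--cell of $Y$ is cut into $3$--cells of $Z$ by disjoint properly
embedded discs. The lower-dimensional cells may be subdivided
arbitrarily. The parts of a $3$--cell then form a tree, so
Lemma~\ref{lem:star} relates $Y'$ and $Z'$ by a number of moves linear
in the size of $Z$.

Lemma~\ref{lem:star}(3) also relates $\T$ to $\T'$ by $O(n)$ moves. Its
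three steps work equally well for a non-simplicial triangulation, where
the starred balls may have identifications on their boundaries. Applied
twice, they turn such a triangulation into a simplicial one.

Triangulate each $2$--cell of the dual of $\T$ by a zigzag, with at most
two diagonals at each corner. This gives a slicing $Y$ of the dual, of
size $O(n)$, and every edge of $Y'$ has degree at most $18$. The dual
has barycentric subdivision $\T'$. So at the cost of $O(n)$ moves,
\emph{we assume from now on that the edges of $\T$ have bounded degree}.
Then every tile has a bounded number of edges. Let $S$ and $S_i$ be
given by Construction~\ref{con:S} for this triangulation.

\subsection{Spirals are short}\label{sec:spirals}

Fix $i\ge1$, put $F=F_i$, and co-orient $F$. In this subsection, slabs
and guts cells are those of $S_i$.

The \begriff{depth} $\rho(y)$ of a tile $y$ of $F$ is the largest $j$
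such that, on each side of $y$, there follow $j$ consecutive slabs
bounded by tiles of $F$. For $|j|\le\rho(y)$, let $y+j$ be the tile
reached by crossing $|j|$ slabs. We move along the co-orientation if
$j>0$, and against it if $j<0$. Then $\rho(y+j)\ge\rho(y)-|j|$.
By~\eqref{eq:wall}, adjacent tiles of depth at least $|j|$ have adjacent
shifts. Since $F$ separates $S^3$, consecutive tiles have opposite
co-orientations. Hence shifts by even numbers preserve orientation and
compose additively.

A \begriff{Brouwer homeomorphism} is an orientation preserving
homeomorphism of the plane without fixed points. We use Franks'
lemma~\cite[Proposition~1.3]{franks} in the following form.

\emph{Let $f$ be a Brouwer homeomorphism. Let $U_1,\dots,U_r$, with
$r\ge1$, be disjoint connected open sets such that
$f(U_j)\cap U_j=\emptyset$. Then there are no positive integers $a_j$
with $f^{a_j}(U_j)\cap U_{j+1}\ne\emptyset$ for all $j$ modulo $r$.}

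Franks states this for open discs. The version above follows because
$U_j$ contains an open disc through any two of its points. We apply it
to the interiors of connected sets of tiles, and we call such sets
disjoint if they have no tile in common.

\begin{lemma}\label{lem:plane}
Let $d>0$ be even. Let $R$ be a connected set of tiles of depth at least
$d$, and let $R^*\subset R$ be non-empty and connected with
$R^*+d\subset R$. Then $R$ embeds in the plane in such a way that the
shift by $d$ agrees on $R^*$ with a Brouwer homeomorphism.
\end{lemma}

\begin{proof}
The slabs on the positive side of $R$ lie in one parallelity component.
Since $S_i$ is tight, its faces are two disjoint discs in $F$, so each
contains at most half of the tiles of $F$. In fact each contains fewer
than half, as they are not adjacent. Let $\widehat R$ be the union of
$R$ with those complementary discs that contain fewer than half of the
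tiles. Then $\widehat R$ is a disc in one face, and the product
structure carries it to the disc $\widehat{R+1}$ in the other.

Repeating this $d$ times extends the shift to an orientation preserving
embedding $\widehat R\to F$. It takes each tile to a different tile in
the same handle, so it has no fixed point. Extend it to a homeomorphism
$h$ of $F$.

We finish with a covering trick from~\cite{brown}. The map $h$ has a
fixed point. Let $U$ be the component of the complement of its fixed set
that contains $\widehat R$. Then $h(U)=U$, because $R$ meets $h(R)$. The
universal cover of $U$ is a plane. Lift the disc $\widehat R$ to it, and
take the lift of $h$ that maps the lift of $R^*$ into the lift of
$\widehat R$.
\end{proof}

\begin{proposition}\label{prop:spiral}
There is an integer $K=O(n)$, independent of $i$, with the following
property. For no even $\delta>0$ is there a path of adjacent tiles of
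$F_i$, all of depth at least $K\delta$, that leads from a tile $y$ to
$y+\delta$.
\end{proposition}

\begin{proof}
Suppose that such a path exists for some $K\ge7$. We show that $K=O(n)$.
Choose the path $e=(y_0,\dots,y_l)$, with $y_l=y_0+\delta$, so that
first $\delta$ and then $l$ is least. Put $E=\{y_0,\dots,y_{l-1}\}$. By
minimality, $e$ is disjoint from $e+j$ for even $j$ with $0<j<\delta$,
and $E$ is disjoint from $E+\delta$.

For $1\le m\le K$, consider the tiles of depth at least $m\delta$, and
let $R_m$ be the component containing $e$. It contains $e+t\delta$ for
$|t|\le K-m$, and $R_{m+1}\pm\delta\subset R_m$ for $m<K$. Call a tile
of $R_6$ \emph{outer} if it is adjacent to a tile not in $R_6$.

\smallskip
\emph{Step 1. The set $R_6$ contains no two tiles $y$ and $y+j$ with $j$
even and $0<j<\delta$.}
Otherwise walk in $R_6$ from $y_0$ to $y$ and on to $y+j$, and then
follow the shift of the first part backwards. This is a path $\eta$ from
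$y_0$ to $y_0+j$, of depth at least $5\delta$.

Let $d=\gcd(j,\delta)$. On the integers in $[0,\delta+j)$, go from $a$
to $a+j$ if $a<\delta$, and to $a-\delta$ otherwise. This is a rotation,
and it leads from $0$ to $d$. Each step is realized by $\eta$ or by the
reverse of $e$, shifted by an even number less than $\delta$. We obtain
a path $\zeta$ from $y_0$ to $y_0+d$, of depth at least $4\delta$.

The union $R^*$ of the sets $(e\cup\zeta)+ad$ for $0\le a<\delta/d$ is
connected, and both $R^*$ and $R^*+d$ lie in $R_3$. Let $f$ be given by
Lemma~\ref{lem:plane}. Then $f(e)=e+d$ is disjoint from $e$, while
$f^{\delta/d}(y_0)=y_l$ lies in $e$. This contradicts Franks' lemma.

\smallskip
\emph{Step 2. There are $O(n)$ outer tiles.}
An outer tile $y$ is adjacent to a tile $z$ with $\rho(z)<6\delta$.
Shift both by $j=\pm\rho(z)$, towards the side that determines
$\rho(z)$. Beyond $y+j$ lies a slab between tiles of $F$.
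By~\eqref{eq:wall}, the cell beyond $z+j$ cannot be a slab, so it is a
guts cell. Only $O(n)$ tiles are adjacent to a tile on a guts cell, so
there are $O(n)$ possibilities for $y+j$. By Step~1, each of them is
within $6\delta$ slabs of a bounded number of tiles of $R_6$.

\smallskip
\emph{Step 3. There are at least $K-5$ outer tiles.}
Apply Lemma~\ref{lem:plane} with $d=\delta$, $R=R_1$ and $R^*=R_2$, and
let $f$ be the resulting homeomorphism. For $t=0,\dots,K-6$ in turn,
choose a maximal connected set of tiles $E_t\subset R_6$ that contains
$E+t\delta$ and is disjoint from $f(E_t)$ and from $E_0,\dots,E_{t-1}$.
This is possible: for $s<t$, the set $E+t\delta$ lies in
$f^{t-s}(E_s)$, which is disjoint from $E_s$ by Franks' lemma.

Each $f(E_r)$ meets $E_{r+1}$. So Franks' lemma also shows that
\begin{equation}\label{eq:order}
f^a(E_t)\text{ and }E_s\text{ have disjoint interiors for }s\le t
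\text{ and }a\ge1.
\end{equation}
By maximality, a tile of $R_6$ adjacent to $E_s$ lies in $f(E_s)$, in
$f^{-1}(E_s)$, or in some $E_r$ with $r\le s$. Suppose that such a tile
also lies in $f^a(E_t)$, with $t\ge s$ and $a\ge1$.
By~\eqref{eq:order} it lies in $f(E_s)$, and then $f^{a-1}(E_t)$ has a
tile in common with $E_s$. Hence
\begin{equation}\label{eq:adj}
\parbox{.8\textwidth}{for $s\le t$ and $a\ge1$, a tile of $R_6$ in
$f^a(E_t)$ can be adjacent to $E_s$ only if $a=1$ and $s=t$.}
\end{equation}

Suppose that some $E_t$ has no outer tile. The tiles $y_{l-1}+t\delta$
in $E_t$ and $y_l+t\delta$ in $f(E_t)$ share an edge. Let $\beta$ be the
boundary circle of $E_t$ through that edge. Let $y$ and $z$ be
consecutive tiles along the far side of $\beta$, with $y$ in $f(E_t)$.
They are adjacent to each other and lie in $R_6$.

If $z$ is not in $f(E_t)$, then by maximality it lies in some $E_s$ with
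$s<t$, or in $f^{-1}(E_t)$. The first case contradicts~\eqref{eq:adj}.
In the second case, the tile $f(y)$ of $f^2(E_t)$ is adjacent to the
tile $f(z)$ of $E_t$. So it lies in $R_6$, again
contradicting~\eqref{eq:adj}.

Thus $\beta$ is a boundary circle of both $E_t$ and $f(E_t)$, and these
sets lie on opposite sides of it. One of them surrounds the other. So
$f$ or $f^{-1}$ maps the disc obtained by filling the holes of $E_t$
into itself, and $f$ has a fixed point. This is absurd. Hence each of
the disjoint sets $E_t$ contains an outer tile, and Step~2 gives
$K=O(n)$.
\end{proof}

\subsection{Compressing the stacks}\label{sec:compress}

We return to the whole system $S$ and fix $K$ as in
Proposition~\ref{prop:spiral}. We first color the tiles, in order to be
able to cut unions of slabs into balls. The argument is a finite version
of the construction of independent generators in~\cite{gaboriau}.

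\begin{lemma}\label{lem:color}
The tiles of $S$ can be colored black and white so that:
\begin{enumerate}
\item edge tiles are black and tetrahedron tiles are white;
\item in each family of parallel face tiles, the black ones are
consecutive;
\item on each sphere, the adjacency graph of the tiles of either color
is a tree.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the colorings with (1) and (2) for which the black set is
connected on each sphere. They exist, since all face tiles may be black.
Take one with the fewest black tiles.

Suppose that there is a black cycle, and choose a side of it. Assume
that each face tile of the cycle is followed on that side by a parallel
black tile. By~\eqref{eq:wall} these tiles belong to a parallel closed
path. It is again a cycle, because the spheres are two-sided. Continuing
in the same direction, we reach a black cycle through a face tile that
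is the last black one in its family. That tile could be made white,
contrary to minimality.

So the black tiles form a spanning tree of $S\cap\T^2$ on each sphere,
and the white tiles form the dual tree.
\end{proof}

A \begriff{stack} is a maximal sequence of consecutive parallel tiles of
one color, together with the slabs between them. The vertex handles, the
(uncut) guts cells and the slabs between tiles of different colors are
the \begriff{remnants}. Each handle contains a bounded number of stacks
and remnants.

A \begriff{block} is a union of consecutive slabs of a stack. It has two
end tiles and a bounded number of walls. Blocks or remnants in different
handles \begriff{overlap} if their intersection is $2$--dimensional. Two
blocks \begriff{match} if their intersection is a whole wall of each.

A \begriff{state} divides each stack into a sequence of consecutive
\begriff{active} blocks and at most one \begriff{frozen} block at either
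end. We require that
\begin{equation}\label{eq:C}
\text{any two active blocks that overlap match.}
\end{equation}
Thus if two active blocks match, and both have an active neighbor on the
same side in their stacks, then these neighbors match too. A
\begriff{letter} is a class of active blocks under the equivalence
relation generated by matching.

The blocks of a letter can be given vertical directions that agree under
matching, in exactly two ways. Indeed, suppose that a closed chain of
matchings reversed the direction of a block. It would either reverse the
co-orientation of the middle tile of the block, or show that its middle
slab lies in a twisted parallelity component.

A state is \begriff{run-free} if no two neighboring active blocks of a
stack belong to the same letter. To \begriff{trim} by $k$ is to absorb
the $k$ outermost active blocks at each end of each stack into the
frozen blocks. A stack with at most $2k$ active blocks becomes a single
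frozen block.

\begin{lemma}\label{lem:trim}
Trimming any state by $K$ makes it run-free.
\end{lemma}

\begin{proof}
Suppose that after trimming, neighbors $b_0$ and $b_1$ are joined by a
chain of matching active blocks. Before trimming, each block of the
chain had $K$ active blocks on either side. Let $b_j$, for
$-K\le j\le K+1$, be the blocks around $b_0,b_1$, in order. Direct $b_0$
towards $b_1$, and transport this direction along the chain.

If it arrived pointing towards $b_0$, the common end tile would be
joined to itself by a path in $S$ that reverses the co-orientation. So
the direction is preserved. By~\eqref{eq:C}, parallel chains join $b_j$
to $b_{j+1}$ for $|j|\le K$. Hence all blocks of these chains meet the
same spheres of $S$ in the same order.

None of these spheres is a vertex link, since tiles of $S_0$ lie at the
ends of stacks. Let $F_i$ be the earliest of them. Let $\delta$ be the
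number of its tiles in $b_0$, counting only one of the two ends. Within
these blocks, all tiles of $S_i$ belong to $F_i$. So the chain gives a
path in $F_i$, of depth at least $K\delta$, from a tile to the
$\delta$--th next tile of $F_i$. These two tiles have the same
co-orientation, so $\delta$ is even. This contradicts
Proposition~\ref{prop:spiral}.
\end{proof}

An active block is \begriff{exposed} if it overlaps a frozen block or a
remnant. Every wall of any other active block is matched by an active
block.

\begin{construction}\label{con:rounds}
Make every slab of every stack an active block, and trim by $K$. This is
state $0$. To pass from state $j$ to state $j+1$, choose a direction for
each letter. Merge any two neighboring active blocks that point at each
other. Then trim by $K+1$.
\end{construction}

\begin{lemma}\label{lem:rounds}
The construction produces run-free states. The directions can be chosen
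so that every state has $O(n^2)$ exposed blocks, and so that state $N$
has no active block for some $N=O(n)$.
\end{lemma}

\begin{proof}
State $0$ is run-free by Lemma~\ref{lem:trim}. Given state $j$, merge
and trim by $1$. Suppose that two of the remaining active blocks
overlap. They contain old active blocks that match, and these point the
same way. The old blocks at which they point are active, so they match
as well. Either both of these point back or neither does. Hence the two
new blocks match, and~\eqref{eq:C} holds. Trimming by a further $K$
gives a run-free state.

Let $a_j$ be the number of pairs of neighboring active blocks in state
$j$, and let $x_j$ be the number of exposed blocks. Choose the
directions independently and uniformly at random. Since the state is
run-free, each such pair is merged with probability $\frac14$. So some
choice gives $a_{j+1}\le\frac34a_j$. Every choice gives
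$a_{j+1}\le a_j$.

The frozen blocks and remnants overlap active blocks along $O(n)$ walls.
So the exposed blocks form $O(n)$ intervals in the stacks, and there are
at least $x_j-O(n)$ pairs of exposed neighbors. An exposed block of
state $j+1$ contains an exposed block of state $j$, or it overlaps one
of the $O(nK)$ active blocks of state $j$ that have just been frozen.
By~\eqref{eq:C}, the latter gives $O(nK)=O(n^2)$ blocks. So every choice
gives $x_{j+1}\le x_j+O(n^2)$, and some choice gives
$x_{j+1}\le\frac34x_j+O(n^2)$.

Use the two choices alternately. As $x_0=O(nK)$, we get $x_j=O(n^2)$ for
all $j$. By~\eqref{eq:weight}, $a_0=2^{O(n)}$. Hence $a_j=0$ after
$O(n)$ rounds, and the next trimming leaves no active block.
\end{proof}

\subsection{From states to triangulations}\label{sec:cells}

Call an edge of the tiling \begriff{neutral} if its two tiles have the
same color, and a \begriff{border} edge otherwise. At each vertex there
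are one neutral edge and two border edges. By Lemma~\ref{lem:color}, the
border edges form one circle on each sphere. Any connected set of tiles
of one color is a disc, and its interior edges are disjoint chords. A
wall between matching blocks is called neutral or a border wall
according to its horizontal edges.

\begin{construction}\label{con:Y}
Fix a run-free state. Let $\B$ be a division of the stacks into blocks
that includes all active blocks of the state. Let $\Or$ be a set of
active blocks that are not exposed, and call its members
\begriff{ordinary}.

Cutting $\Hd$ along the tiles that bound blocks of $\B$ or remnants
gives a regular decomposition. Call one of its open cells
\begriff{special} if it lies in a closed remnant or in a closed block
that is not ordinary. The other open cells lie in ordinary blocks only.
They fall into four classes:
\begin{enumerate}
\item ordinary blocks and neutral walls;
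\item border walls and vertical edges;
\item end tiles and horizontal neutral edges;
\item horizontal border edges and vertices.
\end{enumerate}
The cells of $Y(\B,\Or)$ are the special cells, together with the
connected components of the union of each class.
\end{construction}

\begin{lemma}\label{lem:Y}
$Y(\B,\Or)$ is a regular cellular decomposition of $S^3$. If $m$ blocks
of $\B$ are not ordinary, its size is $O(n+m)$.
\end{lemma}

\begin{proof}
Consider a component of class (1). Its blocks belong to one letter, so
we may direct them. Their initial tiles are distinct, since the spheres
are two-sided. They form a connected set $E$ of one color, hence a disc.

Two of these blocks intersect only if they match. Otherwise they would
either be neighbors in a stack, or meet along a horizontal edge of a
wall. In the latter case, the active block that matches one of them
across that wall is a neighbor of the other. Both cases are excluded in
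a run-free state. So the component is the interior of an embedded ball
$E\times I$.

A component of class (3) is the interior of a disc of one color. A
component of class (4) is an open arc of a border circle. Its closure is
a proper arc, since each sphere has a tile on a guts cell, and that tile
has a special border edge.

A component of class (2) is the interior of a product of part of a
border circle with $I$, lying in the boundary of one of the balls
$E\times I$. That part omits at least one edge. Otherwise all tiles of
the sphere would bound slabs on one side, contrary to tightness. So all
cells have embedded closures.

Near a point that is not special, the new decomposition is the product
of the decomposition of $S$ by colors with that of an interval by the
ends of blocks. It follows that the closure of each cell is a union of
cells.

Every vertex of $Y(\B,\Or)$ is special. We claim that it is a vertex of
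a tile that bounds a remnant or a non-ordinary block. This is clear
unless it lies inside a vertical edge of a non-ordinary block $b$. In
that case it lies on a cutting tile in another handle. The cells on that
tile overlap $b$ without matching it, so they are not ordinary. Hence
there are $O(n+m)$ vertices, and a bounded number of cells meet at each.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:pachner}.}
Take the states $0,\dots,N$ of Lemma~\ref{lem:rounds}. Let $\B_j$ be the
set of all blocks of state $j$, and let $\Or_j$ be the set of its active
blocks that are not exposed. Let $\Or_j^*\subset\Or_j$ consist of the
blocks of $\B_j$ that lie in a block of $\Or_{j+1}$. Put
$$Y_j=Y(\B_j,\Or_j),\qquad Z_j=Y(\B_j,\Or_j^*).$$
The non-ordinary blocks for $Y_j$ are frozen or exposed. Those for $Z_j$
are frozen in state $j$, or become frozen in state $j+1$, or lie in an
exposed block of state $j+1$. So $Y_j$ and $Z_j$ have size $O(n^2)$, by
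Lemmas~\ref{lem:rounds} and~\ref{lem:Y}.

The decomposition $Z_j$ is a slicing of both $Y_j$ and $Y_{j+1}$. From
$Y_j$ it arises by making more cells special, which cuts each ball
$E\times I$ along some of its disjoint neutral walls. From $Y_{j+1}$ it
arises by undoing the merging and the trimming. This cuts the
non-ordinary blocks along tiles. It cuts each ball $E\times I$ along at
most one horizontal disc, since by~\eqref{eq:C} the blocks of that ball
were merged either all or not at all, and at matching levels. Thus
$O(n^2)$ moves relate $Y_j'$ to $Y_{j+1}'$.

State $N$ has no active block, so $Y_N$ is a slicing of $\Hd$ of size
$O(n)$. Also $\Hd'$ is the second barycentric subdivision of $\T$.
Altogether, $O(n^3)$ moves relate $\T$ to $Y_0'$.

Now let $\B_*$ be the division of the stacks into single slabs. Let
$Y_*$ be obtained from $Y(\B_*,\Or_0)$ by cutting the octagonal hubs as
in Subsection~\ref{sec:rooms}. It is a slicing of $Y_0$, of size
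$O(nK)=O(n^2)$, so $O(n^2)$ further moves lead to $Y_*'$.

Every room is a $3$--cell of $Y_*$, except for the parallelity
components. A parallelity component $D\times I$ is divided into cells
$E\times I$ by a decomposition of the disc $D$ into discs. Any such
decomposition of a disc is shellable. So by Lemma~\ref{lem:star} we can
star all parallelity components with $O(n^2)$ moves in total. Each room
is now a cone over its boundary, and these boundaries contain $O(n^2)$
triangles.

Follow the construction in Proposition~\ref{prop:constr}. Whenever two
starred balls are glued along a disc, their union is shellable, and we
star it with $O(n^2)$ moves. After $O(n)$ such steps we have two cones
over $\partial h_{v_0}$. Removing the last tetrahedron of a shelling of
this suspension leaves a shellable ball. Starring that ball gives the
boundary of the $4$--simplex.

We have used $O(n)$ stages of $O(n^2)$ moves each. Every stage starts at
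a triangulation with $O(n^2)$ tetrahedra, and a move changes the number
of tetrahedra by at most three. This proves both bounds. \qed

\end{document}
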